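\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\bi}{\mathrm{bi}}
\newcommand{\id}{\mathrm{id}}

\title{On the $p$-divisible groups of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic $p>0$, we show that
every principally quasi-polarized $p$-divisible group becomes, after adding
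an ordinary factor, the $p$-divisible group of the Jacobian of a smooth
curve. The genus can be any integer beyond an explicit bound independent
of $p$. In particular, every $p$-divisible group is a direct factor of the
$p$-divisible group of a Jacobian. The argument rests on a degeneration of
displays to a superspecial one, and on the Raynaud extensions of stable
curves with elliptic components.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and an algebraically closed field $k$ of that
characteristic. By a \emph{polarized} $p$-divisible group we always mean a
principally quasi-polarized one, that is, a $p$-divisible group $G$ with an
isomorphism $\lambda\colon G\to G^\vee$ satisfying $\lambda^\vee=-\lambda$.
We denote by $\Ord$ the group $\mu_{p^\infty}\times\mathbf Q_p/\mathbf Z_p$
with its standard polarization. A smooth projective connected curve $C/k$
gives a polarized group $\Jac(C)[p^\infty]$, which carries the same
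information as $H^1_{\mathrm{cris}}(C/W(k))$ with its Frobenius and cup
product.

This article is concerned with the problem of deciding which groups arise
from curves. For abelian varieties the corresponding problem goes back to
Manin \cite{Manin} and is well understood; see \cite{OortManin}. For curves
of a fixed genus it is open even up to isogeny
\cite[Question~7.1]{AchterPries}, and a dimension count shows that not every
group can occur. One can instead let the genus grow and ask which groups
occur as direct factors. Pries and Ulmer \cite{PriesUlmer} settled this
modulo $p$: every truncated Barsotti--Tate group of level one is a direct
factor of some $\Jac(C)[p]$. Their proof uses the combinatorial
classification available at level one. This does not extend to $p$-divisible
groups, which have continuous moduli. Nor is it enough to write an abelian
variety as a quotient of a Jacobian, since the quotient map splits in general
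only up to isogeny. To our knowledge the question was open for $p$-divisible
groups, and already for their truncations of level two. We answer it, with
control of the polarization and of the complementary factor.

\begin{thm}\label{thm: main}
Let $G$ be a polarized $p$-divisible group of dimension $a\geq1$ over $k$.
For every $g\geq(4a^2+a)^2$ there is a smooth projective connected curve
$C/k$ of genus $g$ with an isomorphism of polarized groups
\[
\Jac(C)[p^\infty]\simeq G\times\Ord^{g-a}.
\]
\end{thm}

In the language of \cite{OortFoliations}, every central leaf in the moduli
space of principally polarized abelian varieties meets the open Torelli locus
once enough ordinary factors are added.

\begin{cor}\label{cor: direct factor}
Every $p$-divisible group over $k$ is a direct factor of $\Jac(C)[p^\infty]$
for some smooth projective connected curve $C/k$. Every truncated
Barsotti--Tate group of level $m$ over $k$ is a direct factor of
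$\Jac(C)[p^m]$ for some such curve.
\end{cor}

There is also a version in families. A $p$-divisible group is
\emph{biconnected} if both it and its dual are connected. Over a complete
Noetherian local ring with residue field $k$, a $p$-divisible group $X$ has a
canonical biconnected subquotient $X^{\bi}$; see Section~\ref{sec: displays}.

\begin{thm}\label{thm: families}
If $G$ is biconnected, the curve in Theorem~\ref{thm: main} can be chosen so
that the morphism of deformation functors over $W(k)$
\[
\Def(C)\longrightarrow\Def(G,\lambda),\qquad
\mathcal C\longmapsto\Jac(\mathcal C)[p^\infty]^{\bi},
\]
is formally smooth. Hence every polarized deformation of $G$ over a complete
Noetherian local ring with residue field $k$, of equal or mixed
characteristic, comes from a deformation of $C$.
\end{thm}

\subsection{Strategy of the proof}
Put $R=k[[s]]$ and fix an algebraic closure $\Omega$ of $k((s))$. We obtain
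curves by smoothing a union of supersingular elliptic curves, so the groups
within reach are those which specialize to a superspecial group. A given $G$
need not have this property. For instance, supersingular central leaves are
finite, so a supersingular $G$ specializes only to itself. Our main step is
to show that this obstruction disappears after adding an ordinary factor.

\begin{prop}\label{prop: degeneration}
Let $G$ be a biconnected polarized $p$-divisible group of dimension $a\geq1$
over $k$, and put $n=4a^2+a$. There is a polarized $p$-divisible group
$\mathcal G$ over $R$ such that $\mathcal G_k$ is superspecial and
\[
\mathcal G_\Omega\simeq(G\times\Ord^{n-a})_\Omega
\]
as polarized groups.
\end{prop}

To prove it, we enlarge the Dieudonn\'e module $M$ of $G$ to a display $P$
over $R$, whose generic fibre has a projection $\pi$ onto $M$ modulo $p^a$.
The projection has poles at $s=0$. Because of these poles, one can modify the
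Frobenius of $P$ along $\ker\pi$ and still change the summand $M$ of the
closed fibre at will. We use this freedom first to make the closed fibre
superspecial, and then to make $\ker\pi$ ordinary. At that point $\pi$ is an
isomorphism on biconnected parts modulo $p^a$, and a theorem of Lau, Nicole
and Vasiu identifies the generic fibre.

The second step realizes any such family by curves.

\begin{prop}\label{prop: curves}
Let $\mathcal G$ be a polarized $p$-divisible group of dimension $n\geq2$
over $R$ with superspecial closed fibre. For every $g\geq n^2-n+1$ there is a
smooth projective connected curve $C/\Omega$ of genus $g$ with an isomorphism
of polarized groups
\[
\Jac(C)[p^\infty]\simeq\mathcal G_\Omega\times\Ord^{g-n}_\Omega.
\]
\end{prop}

Here we start from a stable curve with $n$ supersingular elliptic components,
any two of which meet at least twice. As the curve deforms, the abelian part
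of its Jacobian runs through all polarized deformations of the product of the
components, and the toric part contributes only ordinary factors. A
specialization argument then brings us back from $\Omega$ to $k$.

\subsection*{Previous works}
The closest result is that of Pries and Ulmer \cite{PriesUlmer} recalled
above, which also covers polarized group schemes of level one. Their curves,
mostly quotients of Fermat curves, are explicit and defined over
$\mathbf F_p$, and ours are not. On the other hand, for an indecomposable
group scheme of order $p^\ell$ their genus bound is $(p^\ell-2)/2$, and the
complementary factor is in general not ordinary. So
Theorem~\ref{thm: main} adds information at level one as well.

Much of the literature concerns coarser invariants. Faber and van der Geer
\cite{FaberGeer} showed that every $p$-rank occurs in every genus. Pries
\cite[Theorem~6.4]{PriesSurvey} gave a criterion for adding ordinary factors
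to a Newton polygon or an Ekedahl--Oort type already realized by a curve, and
proved in \cite{PriesOort} that every symmetric Newton polygon of $p$-rank at
least $g-4$ occurs in genus $g$. Further infinite families are constructed in
\cite{LMPT}. The idea of adding ordinary factors by smoothing a stable curve
comes from these works. Specializations between minimal $p$-divisible groups
are constructed in \cite{HiguchiHarashita};
Proposition~\ref{prop: degeneration} makes no minimality assumption.

Over $\mathbf C$, Codogni and Shepherd-Barron \cite{CodogniSB} studied
Jacobians near the Satake boundary and deduced that there are no stable
Schottky forms. Theorem~\ref{thm: main} is a statement of the same kind for
$p$-divisible groups. Its analogue for abelian varieties themselves is false
over $\mathbf C$: by \cite{EGFS}, a very general principally polarized
abelian variety of dimension at least four is not a direct factor of a
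Jacobian.

\subsection*{Outline of the paper}
Section~\ref{sec: displays} states the results on $p$-divisible groups that
we use. Proposition~\ref{prop: degeneration} is proved in
Section~\ref{sec: degeneration} and Proposition~\ref{prop: curves} in
Section~\ref{sec: curves}; these two sections are independent. The theorems
and the corollary are deduced in Section~\ref{sec: final}. Two elementary
lemmas are postponed to the appendix.

\section{Polarizations and displays}\label{sec: displays}

We write $W=W(k)$ and denote the Frobenius of any ring of Witt vectors by
$\sigma$. Dieudonn\'e modules are covariant, as in \cite{Lau}. Over a perfect
field, polarized $p$-divisible groups correspond to Dieudonn\'e modules
$(M,F,V)$ with a perfect alternating form $\psi$ such that
\begin{equation}\label{eq: adjoint}
\psi(Fx,y)=\sigma\psi(x,Vy).
\end{equation}
In $M/pM$, the subspaces $\ker F=\operatorname{im}V$ and
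$\ker V=\operatorname{im}F$ are then Lagrangian.

\subsection{The biconnected part}
Let $X$ be a $p$-divisible group, or a finite flat commutative group scheme
of $p$-power order, over a complete Noetherian local ring of residue
characteristic $p$. We define $X^{\bi}$ as the quotient of the identity
component of $X$ by its largest subgroup of multiplicative type. This
construction commutes with truncation and with local base change, and a
polarization of $X$ induces one of $X^{\bi}$. Over an algebraically closed
field, a polarized $p$-divisible group of $p$-rank $f$ splits as a polarized
group:
\begin{equation}\label{eq: splitting}
X\simeq X^{\bi}\times\Ord^f.
\end{equation}

\subsection{Truncations and superspecial groups}
We use the following bound of Lau, Nicole and Vasiu on the polarized
isomorphism number.

\begin{thm}[{\cite[Section~1]{LNV}}]\label{thm: cutoff}
Let $(X,\lambda)$ and $(X',\lambda')$ be polarized $p$-divisible groups of
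dimension $d\geq1$ over an algebraically closed field. If
$(X[p^d],\lambda[p^d])$ is isomorphic to $(X'[p^d],\lambda'[p^d])$, then
$(X,\lambda)\simeq(X',\lambda')$.
\end{thm}

A $p$-divisible group over $k$ is \emph{superspecial} if it is a power of
$E[p^\infty]$, with $E$ a supersingular elliptic curve. Equivalently, its
Dieudonn\'e module satisfies $FM=VM$. The classification in
\cite[Proposition~6.1]{LiOort} contains the next statement.

\begin{lemma}\label{lemma: superspecial}
Any two superspecial polarized $p$-divisible groups over $k$ of the same
dimension are isomorphic as polarized groups.
\end{lemma}

\subsection{Symplectic displays}
By a \emph{symplectic display} over $R=k[[s]]$ we mean a finite free
$W(R)$-module $P$ with a perfect alternating form $\psi$, a decomposition
$P=T\oplus L$ into Lagrangian submodules, and a $\sigma$-linear map
$\Psi\colon P\to P$ such that
\[
\psi(\Psi x,\Psi y)=\sigma\psi(x,y).
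\]
For $K=k$ or $K=\Omega$, the module $P_K=P\otimes_{W(R)}W(K)$ is a polarized
Dieudonn\'e module with
\[
F=\Psi\text{ on }T_K,\qquad F=p\Psi\text{ on }L_K,\qquad V=pF^{-1}.
\]
If $h\in\Sp(P,\psi)$, replacing $\Psi$ by $h\Psi$ gives another symplectic
display. Its operators are $hF$ and $Vh^{-1}$.

\begin{lemma}\label{lemma: display}
If $P_k$ is superspecial, there is a polarized $p$-divisible group
$\mathcal G$ over $R$ whose fibres over $k$ and $\Omega$ have polarized
Dieudonn\'e modules $P_k$ and $P_\Omega$.
\end{lemma}

\begin{proof}
The triple $(T,L,\Psi)$ defines a display $\mathcal P$, not necessarily
nilpotent, by \cite[Lemma~9]{Zink}. The conditions on $\psi$ say that it
identifies $\mathcal P$ with its dual in the sense of
\cite[Definition~19]{Zink}.

Lau constructs a functor $\Phi$ from $p$-divisible groups to displays over
any ring in which $p$ is nilpotent. It commutes with base change and duality,
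gives the Dieudonn\'e module over a perfect field, and restricts to an
equivalence between infinitesimal groups and nilpotent displays
\cite[Proposition~2.1, Remark~2.3 and Theorem~C]{Lau}. Since $P_k$ is
biconnected, $\mathcal P$ is nilpotent over each $R/s^i$. We obtain a
compatible system of $p$-divisible groups over these rings, each identified
with its dual. This system comes from a group $\mathcal G$ over $R$ with an
isomorphism $\lambda\colon\mathcal G\to\mathcal G^\vee$, and
$\lambda^\vee=-\lambda$ because this holds on the closed fibre. As
$W(R)=\varprojlim W(R/s^i)$, we have $\Phi(\mathcal G)\simeq\mathcal P$
compatibly with the forms. Base change to $k$ and to $\Omega$ gives the
lemma.
\end{proof}

\section{Degeneration to a superspecial group}\label{sec: degeneration}

In this section we prove Proposition~\ref{prop: degeneration}. Let
$(M,F,V,\psi)$ be the Dieudonn\'e module of $G$; it has rank $2a$. Put
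\[
M_R:=M\otimes_WW(R),\qquad \Lambda:=W(\Omega)/p^a.
\]
A subscript $\Lambda$ denotes extension of scalars from $W$ or $W(R)$ to
$\Lambda$. The Teichm\"uller element $[s]\in W(R)$ maps to a unit in
$\Lambda$ and to zero in $W$.

\subsection{An auxiliary display}

\begin{lemma}\label{lemma: auxiliary}
There are a symplectic display $H$ of rank $8a^2$ over $R$, a decomposition
$H=N\oplus N'$ into Lagrangian submodules, and a $\Lambda$-linear map
$\rho\colon H_\Lambda\to M_\Lambda$ commuting with $F$ and $V$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H_k$ is superspecial;
\item $\rho(N')=0$;
\item $\rho([s]N)$ contains the image of $M$ in $M_\Lambda$;
\item for some $c\geq0$, the image of $M_R$ in $M_\Lambda$ contains
$[s]^c\rho(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction is a semilinear form of the usual linearization by
companion matrices. The group scheme $G[p^a]$ is biconnected, so it is an
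iterated extension of $r:=2a^2$ copies of $\alpha_p$. Thus there is a chain
of submodules
\[
M=M_0\supset M_1\supset\dots\supset M_r=p^aM
\]
whose successive quotients have length one and are killed by $F$ and $V$.
Choose $v_i\in M_{i-1}\setminus M_i$. The $v_i$ generate $M/p^aM$ over $W$,
and
\[
Fv_i\equiv\sum_{j>i}\alpha_{ij}v_j,\qquad
Vv_i\equiv\sum_{j>i}\beta_{ij}v_j\pmod{p^aM}
\]
for some $\alpha_{ij},\beta_{ij}\in W$. Put $c_i=p^{2i}$ and
$x_i=[s]^{-c_i}v_i\in M_\Lambda$. Then
\begin{equation}\label{eq: relation}
(F+V)x_i=\sum_{j>i}\tau_{ij}x_j,\qquad
\tau_{ij}:=\alpha_{ij}[s]^{c_j-pc_i}+\beta_{ij}[s]^{c_j-c_i/p}.
\end{equation}
Both exponents are positive integers, so $\tau_{ij}\in[s]W(R)$.

Let $N$ be the free $W(R)$-module with basis $e_1,\dots,e_r,f_1,\dots,f_r$.
Let $T_N$ and $L_N$ be the spans of the $e_i$ and of the $f_i$, and define
\[
\Psi e_i=f_i+\sum_{j>i}\tau_{ij}e_j,\qquad \Psi f_i=-e_i.
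\]
These vectors form a basis of $N$. Hence the dual module $N'$ has a unique
$\sigma$-linear endomorphism $\Psi$ with
$\langle\Psi x,\Psi y\rangle=\sigma\langle x,y\rangle$ for $x\in N$ and
$y\in N'$. Let $T_{N'}$ and $L_{N'}$ be the annihilators of $T_N$ and $L_N$.
With its standard alternating form, $H=N\oplus N'$ is a symplectic display
for $T=T_N\oplus T_{N'}$ and $L=L_N\oplus L_{N'}$. It has rank $4r=8a^2$, and
on each fibre both summands are stable under $F$ and $V$. On $N_\Omega$ we
have
\begin{align*}
Fe_i&=f_i+\sum_{j>i}\tau_{ij}e_j, & Ff_i&=-pe_i,\\
Ve_i&=-f_i, & Vf_i&=pe_i+\sum_{j>i}\sigma^{-1}(\tau_{ij})f_j.
\end{align*}
The same formulas hold on $N_k$ with $\tau_{ij}=0$, so $FN_k=VN_k$. By
duality $FN'_k=VN'_k$, which proves (i).

Define $\rho(e_i)=x_i$, $\rho(f_i)=-Vx_i$ and $\rho(N')=0$. Clearly
$\rho(Ve_i)=V\rho(e_i)$ and $\rho(Ff_i)=F\rho(f_i)$. Moreover,
\eqref{eq: relation} gives
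\begin{align*}
\rho(Fe_i)&=-Vx_i+(F+V)x_i=F\rho(e_i),\\
\rho(Vf_i)&=px_i-V(F+V)x_i=V\rho(f_i).
\end{align*}
Finally, (iii) and (iv) follow from $\rho([s]^{c_i}e_i)=v_i$ and
$\rho([s]^{c_i/p}f_i)=-Vv_i$.
\end{proof}

\subsection{Changing the closed fibre}
Since $VM/pM$ is Lagrangian in $M/pM$, we can choose a symplectic basis
$u_1,\dots,u_a,w_1,\dots,w_a$ of $M$ such that the $w_i$ span $VM/pM$. Then
$M_R$ is a symplectic display, with $T$ spanned by the $u_i$, with $L$
spanned by the $w_i$, and with
\[
\Psi u_i=Fu_i,\qquad \Psi w_i=V^{-1}w_i.
\]
Its closed fibre is $M$. Define $\gamma\in\Sp(M)$ by $\gamma\Psi u_i=w_i$ and
$\gamma\Psi w_i=-u_i$. The Dieudonn\'e module $(M,\gamma F,V\gamma^{-1})$ is
superspecial.

Form the orthogonal sum $P=M_R\oplus H$. It is a symplectic display of rank
$2a+8a^2=2n$, and the map
\[
\pi\colon P_\Lambda\longrightarrow M_\Lambda,\qquad \pi(x,y)=x+\rho(y),
\]
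commutes with $F$ and $V$. Its adjoint for the alternating forms is
$\pi^*x=(x,\rho^*x)$. By Lemma~\ref{lemma: auxiliary}(ii), the vector
$\rho^*x$ is orthogonal to the Lagrangian $N'_\Lambda$, so it lies in
$N'_\Lambda$. Hence $\rho\rho^*=0$ and $\pi\pi^*=\id$. It follows that
$\pi^*$ preserves the forms, and that there is an orthogonal decomposition
\begin{equation}\label{eq: decomposition}
P_\Lambda=\pi^*(M_\Lambda)\oplus Q,\qquad Q:=\ker\pi.
\end{equation}

Consider the group
\[
\Gamma:=\{h\in\Sp(P)\ :\ \pi h=\pi\text{ on }P_\Lambda\}.
\]
For $h\in\Gamma$, write $P^h$ for the display with structure map $h\Psi$, and
$F_h=hF$, $V_h=Vh^{-1}$ for its operators. We have $\pi F_h=F\pi$ and
$\pi V_h=V\pi$. Taking adjoints by means of \eqref{eq: adjoint} gives
$V_h\pi^*=\pi^*V$ and $F_h\pi^*=\pi^*F$. So, for every $h\in\Gamma$, both
summands in \eqref{eq: decomposition} are stable under $F_h$ and $V_h$, and
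the first is the polarized Dieudonn\'e module of $G_\Omega[p^a]$.

\begin{lemma}\label{lemma: closed fibre}
There is an $h\in\Gamma$ acting on $P_k=M\oplus H_k$ as $\gamma\oplus\id$.
For any such $h$, the Dieudonn\'e module $P^h_k$ is superspecial.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma: auxiliary}(iii), there is a $W(R)$-linear map
$\omega\colon M_R\to[s]N$ such that $\rho\omega$ is the natural map
$M_R\to M_\Lambda$. Define
\[
j\colon M_R\longrightarrow P,\qquad j(x)=(x,-\omega x).
\]
Then $\pi j=0$. Since $N$ is isotropic, $j$ preserves the forms, so $P$ is
the orthogonal sum of $j(M_R)$ and $j(M_R)^\perp$. Let $h$ be $j\gamma j^{-1}$
on the first summand and the identity on the second. The image of $h-\id$
lies in $j(M_R)$, whence $h\in\Gamma$. On the closed fibre $\omega$ vanishes
and $j$ is the inclusion of $M$, so $h$ acts as $\gamma\oplus\id$. The last
assertion follows from the choice of $\gamma$ and
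Lemma~\ref{lemma: auxiliary}(i).
\end{proof}

\subsection{Making the kernel ordinary}

\begin{lemma}\label{lemma: ordinary kernel}
The element $h$ of Lemma~\ref{lemma: closed fibre} can be chosen so that no
non-zero vector of $\overline Q=Q/pQ$ is killed by both $F_h$ and $V_h$.
\end{lemma}

\begin{proof}
The space $\overline Q$ is an orthogonal summand of $P^h_\Omega/p$, and both
it and its complement are stable under $F_h$ and $V_h$. Therefore
\[
Z:=\ker(F_h|_{\overline Q}),\qquad
I_h:=\ker(V_h|_{\overline Q})=F_h(\overline Q)
\]
are Lagrangian subspaces of $\overline Q$. The first does not depend on
$h\in\Gamma$, and $I_{th}=t(I_h)$ for $t\in\Gamma$. Among the elements allowed
by Lemma~\ref{lemma: closed fibre}, choose $h$ with $\dim(I_h\cap Z)$ minimal.
Suppose that this dimension is positive, so that $I_h+Z\neq\overline Q$.

The $\Lambda$-module $Q$ is generated by the vectors $[s]^c(-\rho(y),y)$ with
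$y\in H$, and these come from $P$ by Lemma~\ref{lemma: auxiliary}(iv). Hence
there is a $q\in P$ with $\pi(q)=0$ whose class in $\overline Q$ is not in
$I_h+Z$. The transvection
\[
t(x)=x+[s]\,\psi(x,q)\,q
\]
belongs to $\Gamma$ and acts trivially on $P_k$, so $th$ is again allowed. By
Lemma~\ref{lemma: transvection}, the space $t(I_h)\cap Z$ is strictly smaller
than $I_h\cap Z$. This contradicts the choice of $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: degeneration}]
Take $h$ as in Lemma~\ref{lemma: ordinary kernel}. Applying
Lemma~\ref{lemma: display} to $P^h$ gives a polarized group $\mathcal G$ of
dimension $n$ over $R$ with superspecial closed fibre.

A non-zero biconnected Dieudonn\'e module of finite length contains a
non-zero vector killed by $F$ and $V$. So the biconnected part of
$\overline Q$ vanishes, and by Nakayama's lemma so does that of $Q$. By
\eqref{eq: decomposition}, the biconnected part of $P^h_\Omega/p^a$ is
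$\pi^*(M_\Lambda)$. In other words,
\[
\mathcal G_\Omega^{\bi}[p^a]\simeq G_\Omega[p^a]
\]
compatibly with the polarizations. In particular $\mathcal G_\Omega^{\bi}$
has dimension $a$, and Theorem~\ref{thm: cutoff} gives
$\mathcal G_\Omega^{\bi}\simeq G_\Omega$. We conclude by
\eqref{eq: splitting}.
\end{proof}

\section{The abelian part of a degenerating Jacobian}\label{sec: curves}

We turn to Proposition~\ref{prop: curves}. Fix $n\geq2$ and $g\geq n^2-n+1$,
and let $E_1,\dots,E_n$ be supersingular elliptic curves over $k$. Glue them
along $g-1$ disjoint pairs of points, so that each node joins two different
components and any two components share at least two nodes. This is possible
because $g-1\geq n(n-1)$. The result is a stable curve $C_0$ of genus
$n+(g-1)-n+1=g$.

Let $\mathcal C\to\Spec S$ be the universal deformation of $C_0$ in
characteristic $p$. By \cite[Section~1]{DeligneMumford}, the ring $S$ is a
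power series ring over $k$. Each node $\nu$ has a smoothing parameter
$t_\nu\in S$, the $t_\nu$ are part of a system of coordinates, and
$\mathcal C$ is smooth over the open set $U$ on which all the $t_\nu$ are
invertible.

\subsection{The Raynaud extension}
The group scheme $J=\Pic^0_{\mathcal C/S}$ is semi-abelian
\cite[9.4, Theorem~1]{BLR}, and it is a principally polarized abelian scheme
over $U$. We need two facts from \cite[II, Sections~1--2, and III,
Section~7]{FaltingsChai}. First, there is an extension
\[
0\longrightarrow\mathbf T\longrightarrow\widetilde J
\longrightarrow B\longrightarrow0
\]
of an abelian scheme by a torus over $S$, having the same formal completion
as $J$ along the closed fibre. The polarization of $J_U$ induces a principal
polarization $\lambda_B$ of $B$. Over an Artinian quotient of $S$, the scheme
$B$ is thus the quotient of $J$ by its maximal torus; in particular
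$B_k=E_1\times\dots\times E_n$. Second, over $U$ there is a filtration
\[
\mathbf T[p^\infty]\subset\widetilde J[p^\infty]\subset J[p^\infty]
\]
with \'etale top quotient. The Weil pairing of $J_U$ restricts on
$\widetilde J[p^\infty]$ to the pullback of the Weil pairing of
$(B,\lambda_B)$.

As $\mathbf T[p^\infty]$ is of multiplicative type, we get an isomorphism of
polarized groups
\begin{equation}\label{eq: Raynaud}
J_x[p^\infty]^{\bi}\simeq B_x[p^\infty]^{\bi}
\end{equation}
for every point $x$ of $U$ with values in an Artinian local ring.

\subsection{Versality of the abelian part}
Let $\mathcal D$ be the formal deformation space of $(B_k,\lambda_B)$ in
characteristic $p$. It is formally smooth of dimension $n(n+1)/2$. Let
$\beta\colon\Spf S\to\mathcal D$ be the map classifying $(B,\lambda_B)$.

\begin{lemma}\label{lemma: versal}
For each node $\nu$, the tangent map $d\beta$ is surjective on the hyperplane
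$dt_\nu=0$.
\end{lemma}

\begin{proof}
Put $\mathfrak t_i=\operatorname{Lie}(E_i)$ and
$\mathfrak t=\bigoplus_i\mathfrak t_i$. The product polarization identifies
the space of first-order deformations of $B_k$ with
$\mathfrak t\otimes\mathfrak t$. The deformations to which this polarization
lifts form the subspace $\Theta$ of symmetric tensors. The tangent space of
$\mathcal D$ is a subspace of $\mathfrak t\otimes\mathfrak t$ of the same
dimension as $\Theta$. So it suffices to show that the image of the
hyperplane contains $\Theta$.

The space $\Theta$ is spanned by the symmetric tensors in the subspaces
$(\mathfrak t_i\oplus\mathfrak t_j)^{\otimes2}$, for $i<j$. Such a tensor
corresponds to a deformation
\begin{equation}\label{eq: surface deformation}
A\times\prod_{l\neq i,j}E_l,
\end{equation}
where $A$ is a principally polarized deformation of $E_i\times E_j$ over
$k[\epsilon]$ and the other factors are constant. Choose a node $\mu\neq\nu$
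joining $E_i$ and $E_j$, and let $D_0$ be the curve of genus two obtained by
gluing $E_i$ and $E_j$ at $\mu$ alone. It embeds in its Jacobian
$E_i\times E_j$ as a theta divisor.

The classes of line bundles inducing the polarization of $A$ form a torsor
under the smooth group scheme $A^\vee$
\cite[Proposition~1.2]{DelignePappas}, so $\mathcal O(D_0)$ lifts to $A$.
Since $H^1(E_i\times E_j,\mathcal O(D_0))=0$, its section lifts too. We obtain
a flat deformation $D\subset A$ of $D_0$. The restriction map
$A^\vee\to\Pic^0_{D/k[\epsilon]}$ is an isomorphism, because it is one on the
closed fibre. Thus $\Pic^0_{D/k[\epsilon]}\simeq A$ as deformations.

The curve $C_0$ is obtained from $D_0\sqcup\bigsqcup_{l\neq i,j}E_l$ by
identifying pairs of smooth points. Lift these points to sections of $D$ and
of the constant deformations of the $E_l$, and identify the sections in the
same pairs. This gives a first-order deformation of $C_0$ which is locally
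trivial at all nodes other than $\mu$, so it satisfies $dt_\nu=0$. Its
$\Pic^0$ is an extension of \eqref{eq: surface deformation} by a torus. Hence
its image under $d\beta$ is \eqref{eq: surface deformation}.
\end{proof}

By Lemma~\ref{lemma: formal smoothness} we can now write
\begin{equation}\label{eq: coordinates}
S=\mathcal O(\mathcal D)[[y_1,\dots,y_e]].
\end{equation}
Lemma~\ref{lemma: versal} also shows that $dt_\nu$ does not vanish on
$\ker d\beta$. So the linear part of each $t_\nu$ involves at least one of
the variables $y_i$.

\begin{proof}[Proof of Proposition~\ref{prop: curves}]
By Lemma~\ref{lemma: superspecial}, we may identify $\mathcal G_k$ with
$B_k[p^\infty]$ as a polarized group. By the Serre--Tate theorem
\cite[Theorem~1.2.1]{Katz}, the deformation $\mathcal G$ defines a local
homomorphism $\mathcal O(\mathcal D)\to R$. Using \eqref{eq: coordinates},
extend it to $S\to R$ by $y_i\mapsto b_is$, with $b_i\in k$. The coefficient
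of $s$ in the image of $t_\nu$ is a non-constant affine function of
$(b_1,\dots,b_e)$. Since $k$ is infinite, we can choose the $b_i$ so that none
of these coefficients vanishes.

The resulting point $x\colon\Spec\Omega\to\Spec S$ lies in $U$, and
$B_x[p^\infty]\simeq\mathcal G_\Omega$ as polarized groups. The curve
$C=\mathcal C_x$ is smooth of genus $g$. By \eqref{eq: Raynaud} we have
$\Jac(C)[p^\infty]^{\bi}\simeq\mathcal G_\Omega^{\bi}$, and
\eqref{eq: splitting} finishes the proof.
\end{proof}

For Theorem~\ref{thm: families} we need one more property of this curve.

\begin{lemma}\label{lemma: first order}
Let $C=\mathcal C_x$ be as above. Every polarized deformation of
$\Jac(C)[p^\infty]^{\bi}$ over $\Omega[\epsilon]$ is induced by a deformation
of $C$.
\end{lemma}

\begin{proof}
By \eqref{eq: Raynaud} and \eqref{eq: splitting}, the product of the given
deformation with a constant ordinary group is a polarized deformation of
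$B_x[p^\infty]$. By Serre--Tate it comes from a deformation of
$(B_x,\lambda_B)$. In view of \eqref{eq: Raynaud}, it is enough to obtain the
latter from an $\Omega[\epsilon]$-point of $U$ extending $x$.

Choose a level structure of order at least $3$ and prime to $p$ on $B$. It
gives a map from $\Spec S$ to a smooth fine moduli scheme $\mathcal A/k$. Let
$O$ be the local ring of $\mathcal A$ at the image of the closed point, and
let $z_1,\dots,z_d$ be a regular system of parameters of $O$. Then
$S=k[[z,y]]$ by \eqref{eq: coordinates}. Our deformation of $(B_x,\lambda_B)$
is a $k$-derivation $\delta\colon O\to\Omega$, and $\delta$ is determined by
the values $\delta(z_i)$. The derivation
\[
S\longrightarrow\Omega,\qquad
f\longmapsto\sum_i\delta(z_i)\,\frac{\partial f}{\partial z_i}(x)
\]
extends $\delta$, and so defines the required point.
\end{proof}

\section{Proof of the main theorems}\label{sec: final}

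It remains to combine the two propositions and to specialize from $\Omega$
to $k$.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Ordinary curves exist in every genus \cite{FaberGeer}, which settles the case
$G^{\bi}=0$. Since the bound increases with $a$, we may assume by
\eqref{eq: splitting} that $G$ is biconnected. Put $n=4a^2+a$ and
$X=G\times\Ord^{g-a}$. As $g\geq n^2$, Propositions~\ref{prop: degeneration}
and~\ref{prop: curves} give a smooth curve $C'/\Omega$ of genus $g$ with
$\Jac(C')[p^\infty]\simeq X_\Omega$. In particular, there is an isomorphism
\begin{equation}\label{eq: finite level}
\Jac(C')[p^g]\simeq X[p^g]_\Omega
\end{equation}
of finite group schemes compatible with the polarizations.

The curve $C'$ and the isomorphism \eqref{eq: finite level} descend, with
these properties, to a finitely generated $k$-subalgebra $R'\subset\Omega$.
Let $C$ be the fibre at a $k$-point of $\Spec R'$. It is a smooth projective
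connected curve of genus $g$, and $\Jac(C)[p^g]\simeq X[p^g]$ compatibly with
the polarizations. Theorem~\ref{thm: cutoff} gives
$\Jac(C)[p^\infty]\simeq X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: direct factor}]
For any $p$-divisible group $Y$, the product $Y\times Y^\vee$ has a natural
polarization, and we apply Theorem~\ref{thm: main} to it. The second
assertion follows because every truncated Barsotti--Tate group over $k$ is
the truncation of a $p$-divisible group \cite{Illusie}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: families}]
We repeat the proof of Theorem~\ref{thm: main}, spreading out more data. Let
$G_1,\dots,G_d$ be deformations over $k[\epsilon]$ forming a basis of the
tangent space of $\Def(G,\lambda)$. By Lemma~\ref{lemma: first order}, there
are deformations $C'_i$ of $C'$ over $\Omega[\epsilon]$ and isomorphisms
\begin{equation}\label{eq: first order level one}
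\Jac(C'_i)[p]^{\bi}\simeq G_i[p]\otimes_{k[\epsilon]}\Omega[\epsilon]
\end{equation}
which all agree modulo $\epsilon$. The left-hand side is a quotient
$Y_i''/Y_i'$ of finite flat subgroup schemes of $\Jac(C'_i)[p]$, where $Y_i'$
is of multiplicative type and $\Jac(C'_i)[p]/Y_i''$ is \'etale. After
enlarging $R'$, the curves $C_i'$, these subgroups and the isomorphisms
\eqref{eq: first order level one} descend to $R'[\epsilon]$, together with the
properties just listed.

Specializing, we obtain first-order deformations $C_1,\dots,C_d$ of $C$ and an
isomorphism $\Jac(C)[p]^{\bi}\simeq G[p]$ which carries the deformation
$\Jac(C_i)[p]^{\bi}$ to $G_i[p]$ for each $i$. Truncation identifies the
first-order deformations of a $p$-divisible group over $k$ with those of its
$p$-torsion \cite[Corollaire~4.8]{Illusie}. Hence the $G_i[p]$ are linearly
independent, and so are the deformations $\Jac(C_i)[p^\infty]^{\bi}$. Since
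$\Jac(C)[p^\infty]^{\bi}\simeq G$ as polarized groups, these $d$ deformations
span the tangent space of $\Def(G,\lambda)$.

Thus $\Def(C)\to\Def(G,\lambda)$ is surjective on tangent spaces. Both
functors are pro-representable, the first by a power series ring over $W$, so
Lemma~\ref{lemma: formal smoothness} shows that the map is formally smooth.
The last assertion follows, as formal deformations of $C$ are algebraizable.
\end{proof}

\begin{rmk}
We do not claim that the bound $(4a^2+a)^2$ is sharp, but it cannot be
replaced by one growing more slowly than $a^2$. Suppose that the conclusion of
Theorem~\ref{thm: main} holds in a genus $g\geq2$ for all $G$ of dimension
$a$. Consider the pairs $(C,A)$, where $A$ is a supersingular principally
polarized abelian variety of dimension $a$ and
$\Jac(C)[p^\infty]^{\bi}\simeq A[p^\infty]$ as polarized groups. By
Theorem~\ref{thm: cutoff} they form a constructible set. This set surjects
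onto the supersingular locus, which has dimension $\lfloor a^2/4\rfloor$
\cite{LiOort}. It has finite fibres over $\mathcal M_g$, because supersingular
central leaves are finite \cite{OortFoliations}. Therefore
$3g-3\geq\lfloor a^2/4\rfloor$.
\end{rmk}

\appendix
\section{Two algebraic lemmas}

The first lemma was used to remove the biconnected part of $\ker\pi$.

\begin{lemma}\label{lemma: transvection}
Let $I$ and $Z$ be Lagrangian subspaces of a symplectic vector space
$(Y,\psi)$ over a field. Let $q\in Y\setminus(I+Z)$, let $c$ be a non-zero
scalar, and put $t(x)=x+c\,\psi(x,q)q$. Then $t(I)\cap Z$ is a proper subspace
of $I\cap Z$.
\end{lemma}

\begin{proof}
If $x\in I$ and $t(x)\in Z$, then $c\,\psi(x,q)q\in I+Z$. This forces
$\psi(x,q)=0$ and $t(x)=x$. Hence $t(I)\cap Z\subset I\cap Z\cap q^\perp$.
Since $(I\cap Z)^\perp=I+Z$ does not contain $q$, the space $I\cap Z$ is not
contained in $q^\perp$.
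\end{proof}

The second is the tangent criterion for formal smoothness, in a form which
assumes nothing about the target.

\begin{lemma}\label{lemma: formal smoothness}
Let $O$ be $k$ or $W$, and let $A\to S$ be a local homomorphism of complete
Noetherian local $O$-algebras with residue field $k$. Assume that $S$ is a
power series ring over $O$ and that
\[
\operatorname{Hom}_O(S,k[\epsilon])\longrightarrow
\operatorname{Hom}_O(A,k[\epsilon])
\]
is surjective. Then $S$ is a power series ring over $A$.
\end{lemma}

\begin{proof}
Choose a surjection $O[[z_1,\dots,z_d]]\to A$ such that the $z_i$ give a basis
of $\mathfrak m_A/(\mathfrak m_A^2,p)$. By hypothesis their images are linearly
independent in $\mathfrak m_S/(\mathfrak m_S^2,p)$. They can therefore be
completed to a system of coordinates, so that $S=O[[z,y]]$. In particular
$O[[z]]\to S$ is injective. Thus $A=O[[z]]$ and $S=A[[y]]$.
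\end{proof}

\end{document}
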